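\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\bI}{{\mathbf I}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\nt}{\noindent}
\newtheorem{theorem}{Theorem}

\begin{document}

\title[$J$-functions of finite and affine flag manifolds]{A Closed Formula for the $J$-Functions of Finite and Affine Flag Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

Let $G$ be the complex Kac-Moody group of an indecomposable symmetrizable Cartan matrix, with maximal torus $T$, and let $P\subset G$ be a proper parabolic subgroup whose Levi factor $L\supset T$ is finite dimensional. When $G$ has finite type, $X=G/P$ is an ordinary flag manifold. Otherwise it is Kashiwara's infinite dimensional flag scheme. In either case, the one-pointed genus zero stable maps of degree $d$ that send the marked point to the base point of $X$ form a finite dimensional space $M_d$. The coefficients of the $J$-function are the equivariant integrals
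$$J_d(x,\hbar)=\int_{M_d}\frac1{\hbar(\hbar-\psi)},\qquad x\in{\rm Lie}(T)$$
(see \S3). In finite type the nonequivariant $J$-function is recovered by expanding in $1/\hbar$ and reading the coordinates of $x$ as Chern roots.

\medskip

Bertram, Ciocan-Fontanine and Kim \cite{BCK} found a closed formula for $J_d$ when $G$ is a classical group. It is a sum over the lifts of $d$ to an abelian quotient, and it can be modified term by term to allow a twist by a homogeneous bundle or further marked points \cite{CKS}, \cite{CK}, \cite{Web}. It has recently been extended to flag bundles of type $A$ \cite{CKo}. These results start from a presentation of $X$ as a quotient of a vector space, or as a zero locus in such a quotient.

In this paper we give a formula that uses only the root system. It holds for all finite and affine types, and we show that this range is exact. For the affine Grassmannian it becomes a closed formula for the instanton partition function of an arbitrary gauge group. It is again a sum over lifts of $d$, and it admits both of the modifications just mentioned.

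\medskip

The lifts are the elements $\nu$ of the coroot lattice $\Lambda$. The degree $d(\nu)$ is the class of $\nu$ modulo the coroots of $L$. Let $R_L$ and $W_L$ be the roots and the Weyl group of $L$, and let $(\ ,\ )$ be the invariant form. For each simple coroot $\alpha_i^\vee$ that is not a coroot of $L$, let $\Gamma_i$ be the set of points of $\Lambda$ in the convex hull of $W_L\alpha_i^\vee$, and put $\Gamma=\coprod\Gamma_i$. For $\gamma\in W_L\alpha_i^\vee$ set
\begin{equation}
m_\gamma(x,\hbar)=\frac{(\gamma,\gamma)}2\prod_{\alpha\in R_L}\ \prod_{0\le k<-\alpha(\gamma)}\frac1{\alpha(x)-k\hbar}.\tag{1.1}
\end{equation}
In the finite types $A$, $D$, $E$ this covers all of $\Gamma$. In general $m_\gamma$ is given for every $\gamma\in\Gamma$ by the divided difference formula (2.3.1). Put $I_0=1$ and
\begin{equation}
I_\nu(x,\hbar)=\sum_{\gamma_1+\dots+\gamma_n=\nu}\ \prod_{j=1}^n
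\frac{m_{\gamma_j}(x+\nu_{j-1}\hbar,\hbar)}{\hbar\,(x,\nu_j)+\frac12\hbar^2(\nu_j,\nu_j)},\tag{1.2}
\end{equation}
where the sum is over sequences in $\Gamma$ and $\nu_j=\gamma_1+\dots+\gamma_j$. The length $n$ is the total degree of $d(\nu)$, so there are finitely many sequences in each degree.

\begin{theorem}
The equality
$$J_d(x,\hbar)=\sum_{d(\nu)=d}I_\nu(x,\hbar)$$
holds for all curve classes $d$ on $X$ if and only if $G$ is of finite or affine type.
\end{theorem}

Let $H$ be a simple, simply connected group, with invariant form normalized so that short coroots have square $2$. The $k$-instanton partition function $Z_k(a,\epsilon_1,\epsilon_2)$ is the equivariant integral of $1$ over the Uhlenbeck space of framed $H$-bundles of charge $k$ on the plane \cite{Nek}, \cite{Bra}. Here $a$ lies in the Cartan subalgebra of $H$, and $\epsilon_1,\epsilon_2$ are the weights of the plane. For each long root $\beta$ of $H$ set
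$$u_{\beta^\vee}(a)=\frac1{\beta(a)\,(\beta(a)+\epsilon_1)\prod_{\alpha(\beta^\vee)=1}\alpha(a)},
\qquad\text{and put}\quad u_0=-\sum_{\beta\ \rm long}u_{\beta^\vee},$$
the product being over roots $\alpha$ of $H$.

\begin{theorem}
For every $H$ and every $k$:
$$Z_k=\sum_{\eta_1,\dots,\eta_k}\ \prod_{j=1}^k
\frac{u_{\eta_j-\eta_{j-1}}(a+\epsilon_1\eta_{j-1})}
{j\epsilon_1\epsilon_2+\epsilon_1(a,\eta_j)+\frac12\epsilon_1^2(\eta_j,\eta_j)},$$
where $\eta_0=0$ and each $\eta_j-\eta_{j-1}$ is either zero or a short coroot.
\end{theorem}

Our last theorem holds in every type. Let $V$ be a finite dimensional representation of $L$ whose highest weights are dominant for $G$, so that the homogeneous bundle $\cV$ on $X$ is globally generated. Let $J^V(t)$ be the generating function, with input $t$, of all genus zero descendant invariants twisted by the Euler class of $\cV$ (see (3.1)). Let $y$ be a power series without constant term in the Novikov variables $q$ and in auxiliary variables, whose coefficients are $W_L$-invariant polynomials in $(x,\hbar)$. With $\chi$ running over the weights of $V$, define
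$$I^V(y)=\sum_\nu q^{d(\nu)}\,I_\nu(x,\hbar)\,
\Big(\prod_\chi\prod_{k=1}^{\chi(\nu)}(\chi(x)+k\hbar)\Big)\,e^{y(x+\nu\hbar,\hbar)/\hbar}.$$

\begin{theorem}
For every $G$, $P$, $V$ and $y$,
$$I^V(y)=J^V(t),\qquad t=[\hbar I^V(y)-\hbar]_+ .$$
Here $[\ ]_+$ deletes the principal parts at $\hbar=0$ and at $\hbar=-\alpha(x)/k$, for all positive real roots $\alpha\notin R_L$ and all $k\ge1$.
\end{theorem}

In finite and affine type the ``mirror transformation'' $y\mapsto t$ is invertible, so Theorem 3 computes all genus zero invariants. In particular, the correcting factor of \cite{BCK} for a nonsplit homogeneous bundle is valid on the exceptional flag manifolds (see (5.4)).

\medskip

\nt{\bf Remark.} The number of summation indices in (1.2) grows with $d$. For the classical groups the formula of \cite{BCK} is therefore the shorter one, and the gain is in range.

\medskip

When $P$ is a Borel subgroup, (1.2) is the iteration of the quadratic Toda equation. The equality in Theorem 1 is then due to Kim \cite{Kim} in finite type (see also \cite{Sch}) and to Braverman \cite{Bra} in untwisted affine type. For any $P$ in finite type, the untwisted $J_d$ are also determined by Chow's mirror theorem \cite{Ch}. What we believe to be new is the formula for general parabolics in affine type, including Theorem 2, together with the sharpness in Theorem 1 and Theorem 3.

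Closed formulas for $Z_k$ are known for the classical groups, from the ADHM construction \cite{Nek}, \cite{NS}, and for $k=1$ for all groups \cite{NY}, \cite{KMST}. For exceptional groups and general $k$ there are a blowup recursion proposed in \cite{NY}, an infinite series for the $K$-theoretic function proposed in \cite{CFHM}, and, in type $E$, a description as the norm of a Whittaker vector \cite{BFN}.

The proof compares poles. The characterization of $J$ by its poles is Givental's \cite{Giv1}, \cite{Bro}, and the factor $e^{y/\hbar}$ is modelled on \cite{CK}. To compute the residues of (1.2), we use a Pieri rule to pass between $G/B$ and $G/P$. This exhibits a symmetry under each simple reflection and reduces the computation to $\PP^1$. Versions of the Pieri rule appear in \cite{DE} for Whittaker functions, and in \cite{GMP}, \cite{Ch} for shift operators.

\tableofcontents

\section{Flag manifolds of Kac-Moody groups.}

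\nt{\bf (2.1)\quad Roots.}
The simple roots $\alpha_i$, $i\in\Delta$, are linearly independent, and so are the simple coroots. The invariant form on ${\rm Lie}(T)$ is nondegenerate, and $(\alpha_i^\vee,x)=b_i\alpha_i(x)$ with $b_i=\frac12(\alpha_i^\vee,\alpha_i^\vee)>0$. Let $\Delta_L\subset\Delta$ index the simple roots of $L$. Let $\Lambda^+$ and $\Lambda_L^+$ be the monoids generated by the simple coroots of $G$ and of $L$. We write $2\rho_L$ for the sum of the positive roots $R_L^+$ of $L$, and $R_P$ for the remaining positive roots of $G$, with multiplicities.

Real coroots have positive square. The form on $\Lambda$ is positive definite in finite type and positive semidefinite in affine type. In all other cases $\Lambda^+$ contains a vector of negative square \cite{Kac}. Indecomposability is used only for this trichotomy, so our results in finite type apply to the reductive group $L$ as well.

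For a weight $\chi$ and $\nu\in\Lambda$ put
$$[\chi]_\nu=\frac{\prod_{k\le\chi(\nu)}(\chi(x)+k\hbar)}{\prod_{k\le0}(\chi(x)+k\hbar)},\qquad
V_\nu=\prod_{\chi\ \text{in}\ V}[\chi]_\nu,\qquad g_\nu=\prod_{\alpha\in R_L^+}\frac1{[\alpha]_\nu}.$$
Then
\begin{equation}
[\chi]_{\nu+\nu'}(x)=[\chi]_\nu(x)\,[\chi]_{\nu'}(x+\nu\hbar).\tag{2.1.1}
\end{equation}

\medskip

\nt{\bf (2.2)\quad The flag scheme.}
We take $P$, and the Borel subgroup $B\subset P$, to contain the negative root spaces. We use the following facts from \cite{Kas} and \cite{BFG}. The scheme $X$ is closed in the projective space ${\rm Proj}\,{\rm Sym}$ of an integrable highest weight module. It carries actions of $T$, of lifts of the Weyl group $W$, of the Lie algebra of $G$, and of the pro-unipotent group $N$ of all positive roots. The subgroup $N_P\subset N$ with roots $R_P$ acts simply transitively on an open neighborhood of the base point $o$, and the $W$-translates of this cell cover $X$.

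Thus the $T$-fixed points are the points $wo$, and the tangent weights at $wo$ are $wR_P$. A $W_L$-invariant function $f(x)$ defines a localized equivariant class, with value $f(w^{-1}x)$ at $wo$. Each real root $\alpha\in R_P$ gives an invariant line $\PP_\alpha$ of degree $d(\alpha^\vee)$ joining $o$ to $s_\alpha o$.

\medskip

\nt{\bf (2.2.1)\quad Lemma.} {\it The $\PP_\alpha$ are the only complete irreducible $T$-invariant curves through $o$. There are finitely many of each degree.}

\medskip

{\bf Proof:} In exponential coordinates on $N_P$, such a curve lies in the root spaces proportional to a single $\alpha\in R_P$. At its other fixed point $wo$, some negative multiple of $\alpha$ belongs to $wR_P$. Since $W$ preserves the positive imaginary roots, $\alpha$ is real, and the curve is $\PP_\alpha$.

For the finiteness, grade the dual Kac-Moody algebra by total degree. Its positive part is generated by the part of degree one. That part is a finite sum of integrable lowest weight modules for the dual of $L$, so every graded piece is finite dimensional. \qed

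\medskip

\nt{\bf (2.3)\quad The coefficients $m_\gamma$.}
The affine Grassmannian ${\rm Gr}_L$ parametrizes $L$-bundles $\cP$ on $\PP^1$ trivialized away from $0$. Let $\CC^*$ rotate $\PP^1$ with tangent weight $\hbar$ at $0$. Each $\nu\in\Lambda$ gives a $T\times\CC^*$-fixed point. At this point the line bundle of a weight $\chi$ has degree $\chi(\nu)$, weight $\chi(x)$ at $\infty$ and weight $\chi(x+\nu\hbar)$ at $0$.

Fix $i\notin\Delta_L$ and put $\mu=\alpha_i^\vee$, so that $\alpha(\mu)\le0$ for $\alpha\in R_L^+$. Let $S_i$ be the closure of the $L[[z]]$-orbit of $\mu$. It is a projective variety of dimension $r=-2\rho_L(\mu)$, with fixed point set $\Gamma_i\subset\mu+\Lambda_L^+$. We define $m_\gamma$ to be $b_i$ times the equivariant multiplicity \cite{Bri} of $S_i$ at $\gamma$. A point $\gamma\in W_L\mu$ is smooth, with tangent weights $\alpha-k\hbar$ for $\alpha\in R_L$ and $0\le k<-\alpha(\gamma)$. This gives (1.1).

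All the $m_\gamma$ are computed by localization on a Bott-Samelson resolution $\widetilde S_i\to S_i$ (\cite{KK}, \cite{Bri}). Choose a small generic real vector $p$, dominant for $L$. List the tangent weights $\theta=\alpha-k\hbar$ at $\mu$ as $\theta_1,\dots,\theta_r$, in increasing order of $(\alpha(p)+k)/|\alpha(\mu)|$. This is the order in which the segment from $p$ to $p+\mu$ crosses the affine walls, so it comes from a reduced word. Put $\partial_\theta f=(f(x)-f(x-\theta\alpha^\vee))/\theta$. Then for $W_L$-invariant $f$,
\begin{equation}
\sum_{\gamma\in\Gamma_i}m_\gamma\,f(x+\gamma\hbar)=b_i\,\partial_{\theta_1}\cdots\partial_{\theta_r}\big(f(x+\mu\hbar)\big),\tag{2.3.1}
\end{equation}
and $m_\gamma$ is found by collecting the $2^r$ terms on the right.

\medskip

\nt{\bf (2.3.2)\quad Lemma.} {\it
{\rm (i)} For $\gamma\in\Gamma_i$, the function $m_\gamma$ is a sum of constants divided by products of $r$ forms $\alpha+k\hbar$ with $\alpha\in R_L$. Moreover $m_{w\gamma}(wx,\hbar)=m_\gamma(x,\hbar)$ for $w\in W_L$, and $m_\mu g_\mu=b_i$.

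{\rm (ii)} We have $\chi(\gamma)\ge0$ for all weights $\chi$ of $V$ and all $\gamma\in\Gamma_i$. The operator
$$D_i^Vf=\sum_{\gamma\in\Gamma_i}m_\gamma V_\gamma\,f(x+\gamma\hbar,\hbar)$$
preserves $W_L$-invariant polynomials.

{\rm (iii)} If $\gamma\in\Gamma_i$ is fixed by $W_L$ and $r>0$, then $m_\gamma\to0$ as $\hbar\to\infty$.}

\medskip

{\bf Proof:} Part (i) follows from (2.3.1), the $L$-invariance of $S_i$, and (1.1).

A weight of $V$ is a dominant weight minus a sum of positive roots of $L$, so it is nonnegative on $\mu$. By $W_L$-symmetry and convexity it is nonnegative on $\Gamma_i$. Hence $H^1(\PP^1,(\cP\times_LV)(-\infty))$ vanishes at the fixed points of $S_i$, and therefore everywhere on $S_i$. The corresponding $H^0$ is a vector bundle whose Euler class restricts to $V_\gamma$ at $\gamma$. The characteristic class $f(\cP|_0)$ restricts to $f(x+\gamma\hbar,\hbar)$. So $D_i^Vf$ is $b_i$ times an $L\times\CC^*$-equivariant integral over $S_i$, which proves (ii).

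In (iii), the tangent weights of ${\rm Gr}_L$ at $\gamma$ are $\alpha+k\hbar$ with $\alpha\in R_L\cup\{0\}$ and $k\ge1$. The multiplicity is a polynomial divided by a product of such weights \cite{Bri}, and it is homogeneous of degree $-r<0$. \qed

\section{Genus zero Gromov-Witten theory.}

\nt{\bf (3.1)\quad Based stable maps.}
Let $M_{n,d}$ be the stack of genus zero stable maps $f:(C,p_0,\dots,p_n)\to X$ of degree $d$ with $f(p_0)=o$. Thus $M_d=M_{0,d}$.

\medskip

\nt{\bf (3.1.1)\quad Lemma.} {\it $M_{n,d}$ is a separated Deligne-Mumford stack, locally of finite type and smooth over the stack of prestable curves. Its $T$-fixed locus is proper.}

\medskip

{\bf Proof:} Let $X'$ be a finite union of cells $wN_Po$, including $N_Po$. For large $h$, the subgroup $N_h\subset N$ of roots of height at least $h$ lies in each of the groups $wN_Pw^{-1}$. So $X'$ is an $N_h$-torsor over a smooth scheme $Y$ of finite type, glued from affine spaces.

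Now $N_h$ is a limit of iterated central extensions of vector groups, and a genus zero curve has $H^0(\cO)=\CC$ and $H^1(\cO)=0$. Hence any family of based maps to $Y$ lifts uniquely to $X'$. Maps to $Y$ form an algebraic stack, locally of finite type \cite{HR}. The pullback of $TY$ to $X'$ is generated by the vector fields coming from the Lie algebra of $G$. So $H^1(C,f^*TY(-p_0))=0$, which gives smoothness.

These open substacks exhaust $M_{n,d}$. It is Deligne-Mumford by stability, and separated because $X$ is. By (2.2.1) the fixed components are indexed by finitely many decorated trees, and each is a finite quotient of a product of spaces $\overline M_{0,l}$, as in \cite{GP}. \qed

\medskip

Integrals over $M_{n,d}$ are defined by the localization formula. In finite type they are the usual equivariant integrals.

By a {\it series} we mean a power series in $q$ and auxiliary variables whose coefficients are $W_L$-invariant rational functions of $(x,\hbar)$. Poles and residues are taken coefficientwise, in the variable $\hbar$ over the field $\CC(x)$. An {\it input} is a series $t$ without constant term that is regular at $\hbar=0$ and at $\hbar=\pm\alpha/k$, for all real $\alpha\in R_P$ and $k\ge1$. Let $\cV_{n,d}$ be the bundle with fibre $H^0(C,f^*\cV(-p_0))$, and set
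$$J^V(t)=1+\frac t\hbar+\sum_{n,d}\frac{q^d}{n!}\int_{M_{n,d}}
\frac{{\rm Euler}(\cV_{n,d})\prod_{j=1}^nt(ev_j,-\psi_j)}{\hbar(\hbar-\psi_0)}.$$
On a fixed component where $ev_j=wo$, the $j$th factor means $t(w^{-1}x,-\psi_j)$. It is defined because $\psi_j$ is either nilpotent or of the form $-w\alpha/k$. For $V=0$ and $t=0$ we obtain $\sum q^dJ_d$, with $J_0=1$.

\medskip

\nt{\bf (3.2)\quad Characterization by poles.}
For $\nu\in\Lambda$ put
$$\ell_\nu=(x,\nu)+\tfrac12(\nu,\nu)\hbar.$$
When $(\nu,\nu)\neq0$, let $\hbar_\nu$ be the zero of $\ell_\nu$. If $\nu=k\alpha^\vee$ with $\alpha\in R_P$ real and $k\ge1$, then $\hbar_\nu=-\alpha/k$ and $x+\nu\hbar_\nu=s_\alpha x$. For such $\nu$ define
$$C^P_\nu=\Res_{\hbar=\hbar_\nu}\prod_{\beta\in R_P,\ s_\alpha\beta\notin R_P}\frac1{[\beta]_\nu}.$$
The product is finite, and its pole is simple and comes from $\beta=\alpha$. For all other $\nu$ put $C^P_\nu=0$.

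\medskip

\nt{\bf (3.2.1)\quad Lemma (Givental).} {\it Let $F$ be a series with constant term $1$. Then $F=J^V(t)$ for some input $t$ if and only if:

{\rm (a)} for each $\nu=k\alpha^\vee$ as above, $F$ is regular at $-\hbar_\nu$, has at most a simple pole at $\hbar_\nu$, and
$$\Res_{\hbar=\hbar_\nu}F=q^{d(\nu)}C_\nu^P\,\big(V_\nu\cdot F(s_\alpha x,\hbar)\big)\big|_{\hbar=\hbar_\nu};$$

{\rm (b)} $\hbar\log F$ is regular at $\hbar=0$.

\nt In that case $t=[\hbar F-\hbar]_+$.}

\medskip

{\bf Proof:} We recall the argument (compare \cite{Giv1}, \cite{Bro}) in order to check that it applies to $X$. Let $F=J^V(t)$.

Consider first the fixed maps for which $p_0$ lies on a $k$-fold cover $f$ of $\PP_\alpha$. Here $\psi_0=\hbar_\nu$, so these maps contribute a term $e_\nu/(\hbar-\hbar_\nu)$ to $\hbar F$. At the far end of the cover there is no special point, or a marked point, or a stable map based at $s_\alpha o$. The three cases give the three terms of $\hbar F(s_\alpha x,\hbar)$ at $\hbar=\hbar_\nu$. The cover itself contributes $q^{d(\nu)}/k$, times the Euler class of $H^0(f^*\cV(-p_0))$, divided by that of the moving part of $H^0(f^*TY(-p_0))$.

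For an equivariant bundle $E$ on the cover, the character of $H^\bullet(E(-p_0))$ depends only on the difference of the fibres of $E$ at the two ends. A summand $e^{s_\alpha\beta}-e^\beta$ of that difference contributes $[\beta]_\nu|_{\hbar=\hbar_\nu}$ to the Euler class. For $TY$ the difference is the sum of these terms over the $\beta\in R_P$ with $s_\alpha\beta\notin R_P$. The only weight equal to zero is $\alpha+k\hbar_\nu$, and omitting it and dividing by $k$ amounts to taking the residue. This gives the residue formula in (a).

Put $\varepsilon=t+\sum e_\nu/(\hbar-\hbar_\nu)$, which is regular at $\hbar=0$. On the remaining fixed loci $p_0$ lies on a contracted component, and summing over them gives
$$\hbar F=\hbar+\varepsilon(\hbar)+\sum_{n\ge2}\frac1{n!}\int_{\overline M_{0,n+1}}\frac{\prod_{j=1}^n\varepsilon(-\psi_j)}{\hbar-\psi_0}.$$
This proves the rest of (a) and shows that $t=[\hbar F-\hbar]_+$. The right side lies on the Lagrangian cone of a point. By \cite{Giv2} it therefore equals $\hbar e^{u/\hbar}$ times a power series in $\hbar$, with $u$ independent of $\hbar$. This is (b).

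Conversely, let $F$ satisfy (a) and (b). Then $t=[\hbar F-\hbar]_+$ is an input. Suppose that $F\ne J^V(t)$, and let $e$ be a nonzero coefficient of lowest order in the difference. By (a), $e$ has no pole at any $-\alpha/k$, since those residues are determined by coefficients of lower order. By (b), $\hbar e$ has no pole at $0$. So $\hbar e=[\hbar e]_+=0$, a contradiction. \qed

\medskip

The tangent weights of $G/B$ at its base point are $R_P\cup R_L^+$, and $R_P$ is stable under $W_L$. So the description of $C^P_\nu$ by characters, in the proof above, gives for $d(\nu)\ne0$ and $(\nu,\nu)>0$:
\begin{equation}
C_\nu^B=C_\nu^P\cdot g_\nu|_{\hbar=\hbar_\nu},\qquad C^P_{w\nu}(wx)=C^P_\nu(x)\quad(w\in W_L).\tag{3.2.2}
\end{equation}

\section{The formula as a difference operator.}

\nt{\bf (4.1)\quad A conjugation.}
Consider the ring of formal sums $\sum_{\nu\in\Lambda^+}a_\nu(x,\hbar)\tau^\nu$ with rational coefficients, where $\tau^\nu a(x,\hbar)=a(x+\nu\hbar,\hbar)\tau^\nu$. Put
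$$Q=\tfrac12(x,x),\qquad D=\sum_{\gamma\in\Gamma}m_\gamma\tau^\gamma,\qquad \bI=\sum_\nu I_\nu\tau^\nu.$$
Since $[\tau^\nu,Q]=\hbar\ell_\nu\tau^\nu$, removing the last step of each sequence in (1.2) gives
\begin{equation}
\bI\,(Q-D)=Q\,\bI.\tag{4.1.1}
\end{equation}
As $\ell_\nu\ne0$ for $\nu\ne0$, the operator $\bI$ is the only solution of (4.1.1) with constant term $1$.

By (2.1.1), the substitution $\tau^\nu\mapsto V_\nu\tau^\nu$ is a ring automorphism. It takes $D$ and $\bI$ to operators $D^V$ and $\bI^V$, which again satisfy (4.1.1). If $\tau^\nu$ acts on functions by $f\mapsto q^{d(\nu)}f(x+\nu\hbar,\hbar)$, then
$$I^V(y)=\bI^V e^{y/\hbar}.$$

\medskip

\nt{\bf (4.2)\quad The poles of $I$.}
For $\nu\in\Lambda$ with $d(\nu)\ne0$ and $(\nu,\nu)\ne0$, put
$$r^P_\nu=\Res_{\hbar=\hbar_\nu}I_\nu .$$
It vanishes unless $\nu\in\Lambda^+$. By (2.3.2)(i), $r^P_{w\nu}(wx)=r^P_\nu(x)$ for $w\in W_L$.

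\medskip

\nt{\bf (4.2.1)\quad Lemma.} {\it Let $F=I^V(y)$.

{\rm (i)} Each coefficient of $F$ is $W_L$-invariant. It is a polynomial divided by a product of factors $\hbar$ and $\ell_\nu$, with $\nu\in\Lambda^+$ and $d(\nu)\ne0$.

{\rm (ii)} If $d(\nu)\ne0$ and $(\nu,\nu)\neq0$, then $F$ has at most a simple pole at $\hbar_\nu$, with residue
$$q^{d(\nu)}r^P_\nu\,\big(V_\nu\cdot F(x+\nu\hbar,\hbar)\big)\big|_{\hbar=\hbar_\nu}.$$

{\rm (iii)} $\hbar\log F$ is regular at $\hbar=0$.}

\medskip

{\bf Proof:} (i) Let $s$ be a new variable. Up to powers of $\hbar$, each coefficient of $F$ is a sum of values at $s=Q(x)$ of expressions
$$\Theta=D^V_{i_1}\frac1{Q-s}\,D^V_{i_2}\frac1{Q-s}\cdots D^V_{i_n}\frac f{Q-s},$$
where $f$ is a $W_L$-invariant polynomial. By (2.3.2)(ii), the expansion of $\Theta$ at $s=\infty$ has $W_L$-invariant polynomial coefficients. Multiply $\Theta$ by $\prod(Q(x+\nu\hbar)-s)$, taken over the nonzero partial sums $\nu$ that occur. The result is a polynomial in $s$, and hence a polynomial in $(x,\hbar,s)$. Now set $s=Q(x)$.

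(ii) The form $\ell_\nu$ is not proportional to any $\alpha+k\hbar$ with $\alpha\in R_L$, because $d(\nu)\ne0$. It is proportional to a nonzero $\ell_{\nu'}$ only if $\nu'=c\nu$ with $c^2=c$, that is, if $\nu'=\nu$. So a term of (1.2) has a pole at $\hbar_\nu$ only if one of its partial sums equals $\nu$. This happens at most once, since the degrees increase. Cut the sequence at that place. The initial parts sum to $I_\nu$. For the final parts, use (2.1.1) and
$$\ell_{\nu+\nu'}(x)=\ell_\nu(x)+\ell_{\nu'}(x+\nu\hbar).$$
Where $\ell_\nu=0$, they sum to $F(x+\nu\hbar,\hbar)$.

(iii) Let $O$ be the ring of rational functions with no pole along $\hbar=0$. It contains $m_\gamma V_\gamma$, and it contains $1/\ell_\nu$ for $\nu\neq0$. The shifts preserve $O$ and are the identity modulo $\hbar$. Let $\mathcal D$ consist of the operators with coefficients in $O$ that have finitely many terms of each total degree and none of degree zero. Then $[\mathcal D,\mathcal D]$ and $[\mathcal D,Q]$ lie in $\hbar\mathcal D$. So for $A\in\mathcal D$, conjugation by $e^{A/\hbar}$ preserves $Q+\mathcal D$.

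If $\sum h_\nu\tau^\nu$ is the part of lowest positive degree of an element of $Q+\mathcal D$, conjugation with $A=-\sum(h_\nu/\ell_\nu)\tau^\nu$ removes it. Starting from $Q-D^V$ and using the uniqueness in (4.1), we get
$$\bI^V=\cdots e^{A_2/\hbar}e^{A_1/\hbar},$$
with $A_n\in\mathcal D$ of total degree $n$.

It remains to see that each factor preserves the set of $e^{u/\hbar}$, where $u$ has coefficients in $O$ and no constant term. For $A=\sum a_\nu\tau^\nu$, define $u_s$ by $e^{u_s/\hbar}=e^{sA/\hbar}e^{u/\hbar}$. Then
$$\frac{\partial u_s}{\partial s}=\sum_\nu q^{d(\nu)}a_\nu\exp\frac{u_s(x+\nu\hbar)-u_s(x)}\hbar .$$
By induction on the degree in $q$, the coefficients of $u_s$ lie in $O[s]$. \qed

\medskip

\nt{\bf (4.3)\quad The Pieri rule.}
Let $\bI^B$ be the operator $\bI$ for $G/B$, and let $\bI^L$ be the operator $\bI$ for the full flag manifold $F_L=L/(B\cap L)$. The corresponding operators $D$ are $\sum b_i\tau^{\alpha_i^\vee}$, summed over $\Delta$ and over $\Delta_L$ respectively. Let $\phi$ be the automorphism $\tau^\nu\mapsto g_\nu\tau^\nu$.

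\medskip

\nt{\bf (4.3.1)\quad Lemma.} {\it Suppose that the equality of Theorem 1 holds for $F_L$. Then $\bI^B=\phi(\bI)\,\bI^L$. Consequently, if $d(\nu)\ne0$ and $(\nu,\nu)\ne0$,}
$$r^B_\nu=r^P_\nu\cdot g_\nu|_{\hbar=\hbar_\nu}.$$

{\bf Proof:} Fix $i\notin\Delta_L$ and let $\mu=\alpha_i^\vee$. We first show that
\begin{equation}
\Big(\sum_{\gamma\in\Gamma_i}m_\gamma g_\gamma\tau^\gamma\Big)\bI^L=b_i\,\bI^L\tau^{\mu}.\tag{4.3.2}
\end{equation}

Consider the smooth projective variety $\cP\times_LF_L$ over $\widetilde S_i\times\PP^1$. Take the genus zero stable maps to it that are constant in $\widetilde S_i$, have degree one over $\PP^1$, and have one marked point, lying over $\infty$. The class of such a map is the cocharacter $e$ for which the line bundle of each weight $\chi$ has degree $\chi(e)$. The moduli space is proper, of virtual dimension
$$\dim S_i+\dim F_L+2\rho_L(e)=\dim F_L+2\rho_L(e-\mu).$$
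Since $\cP$ is trivialized at $\infty$, there is an evaluation map to $F_L$. Let $v$ be the sum over $e$ of the push-forwards of the virtual classes, weighted by formal monomials $\xi^e$.

We compute $v$ by virtual localization \cite{GP}, as for the shift operators of \cite{Iri}. A fixed map over $\gamma\in\Gamma_i$ consists of the section through a fixed point $w$ of $F_L$, with trees attached over $0$ and $\infty$. The section and the tree over $0$ contribute a class $\Phi_\gamma$. Its value at the base point of $F_L$ is
$$\xi^\gamma g_\gamma(x,\hbar)\sum_{e\in\Lambda_L^+}\xi^eJ^{F_L}_e(x+\gamma\hbar,\hbar),$$
and its value at $w$ is obtained by replacing $(x,\gamma)$ with $(w^{-1}x,w^{-1}\gamma)$. The tree over $\infty$ applies to this class an invertible operator $U=1+O(\xi)$, formed from the two-point invariants of $F_L$. The operator $U$ does not depend on $\gamma$, because the action on the fibre over $\infty$ does not. Thus
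$$b_i\,v=U\sum_{\gamma\in\Gamma_i}m_\gamma\Phi_\gamma .$$

Only exponents $e\in\mu+\Lambda_L^+$ occur on the right. For such $e\ne\mu$ the virtual dimension exceeds $\dim F_L$, so the push-forward vanishes. For $e=\mu$ the push-forward is a constant $c$. So $v=c\,\xi^\mu$. The same argument for the trivial bundle over a point gives $U\Phi_0=1$. Hence
$$\sum m_\gamma\Phi_\gamma=c\,b_i\,\xi^\mu\Phi_0.$$
Restrict this to the base point. The coefficient of $\xi^\mu$ gives $c=1$, since $m_\mu g_\mu=b_i$. By the hypothesis on $F_L$, the restricted identity is (4.3.2).

Summing (4.3.2) over $i$ and using (4.1.1) for $F_L$, we get
$$(Q-\phi(D))\,\bI^L=\bI^L\Big(Q-\sum_{i\in\Delta}b_i\tau^{\alpha_i^\vee}\Big).$$
So $\phi(\bI)\bI^L$ solves (4.1.1) for $G/B$, and it equals $\bI^B$. In coefficients,
$$I^B_\nu=\sum_{\nu-\nu'\in\Lambda_L^+}I_{\nu'}\,g_{\nu'}\,I^L_{\nu-\nu'}(x+\nu'\hbar,\hbar).$$
The last two factors depend on $x$ only through roots of $L$, so they are regular at $\hbar_\nu$. If $\nu'\ne\nu$, a sequence with sum $\nu'$ cannot pass through $\nu$, because $d(\nu')=d(\nu)$. Only $\nu'=\nu$ contributes to the residue. \qed

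\section{Proof of Theorem 1 and of Theorem 3.}

\nt{\bf (5.1)\quad Reduction to residues.}
Consider the following statement for $G/P$:
$$(\dag)\qquad r^P_\nu=C^P_\nu\quad\text{whenever }d(\nu)\ne0\text{ and }(\nu,\nu)>0 .$$

\nt{\bf (5.1.1)\quad Lemma.} {\it If $(\dag)$ holds, then Theorem 3 holds for $G/P$. If in addition $G$ is of finite or affine type, then so does the equality of Theorem 1.}

\medskip

{\bf Proof:} By (4.2.1)(i), $I^V(y)$ is regular at each $\hbar=\alpha/k$, since $-k\alpha^\vee\notin\Lambda^+$. By $(\dag)$ and parts (ii) and (iii) of (4.2.1), it satisfies the other conditions of (3.2.1). This proves Theorem 3.

Now let $V=0$ and $y=0$, and suppose that the form on $\Lambda$ is positive semidefinite. We must show that $t=0$. If $(\nu,\nu)=0$, then $\ell_\nu$ does not involve $\hbar$. If $(\nu,\nu)>0$ and $\nu$ is not a positive multiple of a real coroot, then $r_\nu^P=0$ by $(\dag)$. So by (4.2.1) the only poles are at $0$ and at the points $-\alpha/k$. It is therefore enough to show that, for $\nu\ne0$, every term of (1.2) is $O(\hbar^{-2})$ as $\hbar\to\infty$.

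The numerators are bounded, by (2.3.2)(i). Each denominator grows like $\hbar^2$, or like $\hbar$ if $(\nu_j,\nu_j)=0$. This leaves only the case of a single step $\gamma\in\Gamma_i$ with $(\gamma,\gamma)=0$. Such a $\gamma$ is orthogonal to $\Lambda$, so it is fixed by $W_L$. It differs from $\alpha_i^\vee$, so $\dim S_i>0$. Now (2.3.2)(iii) applies. \qed

\medskip

\nt{\bf (5.2)\quad Computing the residues.}
We prove $(\dag)$ first for $P=B$, by induction on the height of $\nu$. Both sides vanish if $\nu\notin\Lambda^+$. If $\nu=k\alpha_i^\vee$, then (1.2) has a single term:
$$I^B_\nu=\frac1{k!\,\hbar^k\prod_{j=1}^k(\alpha_i+j\hbar)}.$$
At $\hbar=-\alpha_i/k$ we have $k!\,\hbar^k=\prod_{j=k+1}^{2k}(\alpha_i+j\hbar)$. So $I^B_\nu$ has the same residue as $1/[\alpha_i]_\nu$, which is $C_\nu^B$. In particular $(\dag)$ holds for $\PP^1$. By (5.1.1), Lemma (4.3.1) is therefore available for the parabolics $P_i$ with $\Delta_L=\{i\}$.

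Let $\nu\in\Lambda^+$ have positive square and not be a multiple of a simple coroot. There is an $i$ with $\alpha_i(\nu)>0$. Then $s_i\nu$ has smaller height and the same square, and both $\nu$ and $s_i\nu$ have nonzero degree for $P_i$. By induction $r^B_{s_i\nu}=C^B_{s_i\nu}$. The factors $g$ in (3.2.2) and (4.3.1) are finite and nonzero. These relations and the symmetry under $s_i$ give in turn
$$r^{P_i}_{s_i\nu}=C^{P_i}_{s_i\nu},\qquad r^{P_i}_\nu=C^{P_i}_\nu,\qquad r^B_\nu=C^B_\nu .$$

So $(\dag)$ holds for all full flag manifolds. In particular, by (5.1.1), the equality of Theorem 1 holds for $F_L$, for every $L$. Lemma (4.3.1) now applies to every $P$, and together with (3.2.2) it gives $(\dag)$ for $G/P$. This proves Theorem 3 and the ``if'' part of Theorem 1.

\medskip

\nt{\bf (5.3)\quad The indefinite types.}
Suppose that $\nu_*\in\Lambda^+$ has negative square. Choose a generic real $x$ with all $\alpha_i(x)>0$, and consider the finitely many forms $\ell_\nu$ with $0<\nu\le\nu_*$. They are all positive at $\hbar=0$. Increase $\hbar$ until one of them first vanishes, and call it $\ell_\nu$. Then $(\nu,\nu)<0$. By genericity the other forms are still positive at this value of $\hbar$.

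For $P=B$ the $m_\gamma$ are positive constants. So $\ell_\nu I_\nu^B$ is a nonempty sum of positive terms there, and $r^B_\nu\ne0$. For any $P$ we have $d(\nu)\ne0$, since $L$ has finite type. Hence $r^P_\nu\ne0$ by (4.3.1).

By (4.2.1)(ii), the right side of Theorem 1 has a pole at $\hbar_\nu$ in degree $d(\nu)$. But $J_d$ has poles only at $0$ and at the points $-\alpha/k$ with $\alpha$ real, and $\nu$ is not proportional to a real coroot. This completes the proof of Theorem 1. \qed

\medskip

\nt{\bf (5.4)\quad The mirror transformation.}
In finite and affine type, the proof of (5.1.1) shows that $I^V(y)$ has poles only at $0$ and at the points $-\alpha/k$. So $t$ is the polynomial part of $\hbar I^V(y)-\hbar$ at $\hbar=\infty$.

In finite type, (4.2.1)(i) shows that the expansion at $\hbar=\infty$ has coefficients in $\CC[x]^{W_L}=H^*_G(X)$. Since $t=y+O(q)+O(y^2)$, any polynomial input $t$ is reached by solving for $y$ order by order. The same holds in affine type after inverting the null root $\delta(x)$, which all our operators treat as a scalar. The $W_L$-invariant polynomials separate the fixed points, so by multilinearity Theorem 3 determines all genus zero descendant invariants.

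Now let $G$ have finite type. By (2.3.2)(i), $I_\nu V_\nu$ is homogeneous of degree $-\int_{d(\nu)}(c_1(X)-c_1(\cV))$. If this degree is at most $-2$ for every nonzero effective class, then $y=0$ gives $t=0$. We obtain:

\medskip

\nt{\bf (5.4.1)\quad Corollary.} {\it Let $X$ be a flag manifold of any finite type. If $c_1(X)-c_1(\cV)$ has degree at least $2$ on each line $\PP_{\alpha_i}$, $i\notin\Delta_L$, then the $\cV$-twisted $J$-function is given by}
$$J^V_d=\sum_{d(\nu)=d}I_\nu\prod_\chi\prod_{k=1}^{\chi(\nu)}(\chi+k\hbar).$$

By \cite{KKP}, the twisted invariants are those of the zero locus of a transverse section of $\cV$, with insertions restricted from $X$.

\section{Instantons.}

\nt{\bf (6.1)\quad The affine Grassmannian.}
Let $G$ be the untwisted affine group of $H$, and let $L$ have the roots of $H$. The one simple coroot outside $L$ is $K-\theta^\vee$, where $K$ is central and $\theta$ is the highest root. So $\Gamma$ consists of $K$ and of the $K+\beta^\vee$ with $\beta$ long.

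Let $a$ be the finite part of $x$, and put $\epsilon_1=\hbar$ and $\epsilon_2=(x,K)$. Since $K$ is orthogonal to $\Lambda$,
$$\hbar\,\ell_{jK+\eta}=j\epsilon_1\epsilon_2+\epsilon_1(a,\eta)+\tfrac12\epsilon_1^2(\eta,\eta).$$
For a long root $\beta$, the only roots with $|\alpha(\beta^\vee)|>1$ are $\pm\beta$. Those with $\alpha(\beta^\vee)=1$ come in pairs $\alpha,\beta-\alpha$. Hence (1.1) gives $m_{K+\beta^\vee}=u_{\beta^\vee}$. Taking $f=1$ in (2.3.1) gives $m_K=u_0$.

So by Theorem 1, the right side of Theorem 2 equals $J_k$. It remains to identify $J_k$ with $Z_k$.

\medskip

\nt{\bf (6.2)\quad Proof of Theorem 2.}
We use the following results of \cite{BFG} (see also \cite{BFN}).

\smallskip

$\bullet$ $X$ parametrizes $H$-bundles on $\PP^1$ with a formal trivialization at $\infty$. The space $\Bun^k$ of $H$-bundles of charge $k$ on $\PP^1\times\PP^1$, framed along the two lines at infinity, is the space of degree $k$ maps $(\PP^1,\infty)\to(X,o)$.

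\smallskip

$\bullet$ Fix an embedding $H\subset SL_n$. The normalization $\mathcal U$ of the Uhlenbeck space is finite over the affine ADHM variety for $SL_n$. It contains $\Bun^k$ as an open set whose complement has codimension at least $2$.

\smallskip

$\bullet$ The stack of ADHM data is the stack of perverse coherent sheaves framed at infinity (\cite{BFG}, \S5). These are the complexes with torsion free $H^0$, with $H^1$ of finite length, and with no other cohomology.

\smallskip

Let $\cG$ be the stack of genus zero stable maps to $X\times\PP^1$ of degree $(k,1)$ that have no component over $\infty$ and send the point over $\infty$ to $o$. As in (3.1.1), it is smooth and separated, and it contains $\Bun^k$ as a dense open set. The fixed locus of the rotation of $\PP^1$ is $M_k$, with normal Euler class $\hbar(\hbar-\psi)$. So localization gives $\int_\cG1=J_k$. Equivariant integrals of $1$ are unchanged by proper birational maps. It therefore suffices to extend the identity of $\Bun^k$ to a proper map $\cG\to\mathcal U$.

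A point of $\cG$, with domain $C$, gives a vector bundle of rank $n$ on $C\times\PP^1$. It is trivial on $C\times\infty$, hence on all but finitely many $C\times z$. Consider its derived push-forward to $\PP^1\times\PP^1$. By this generic triviality, its $H^0$ is torsion free and its $H^1$ has finite support. It is framed at infinity, and its formation commutes with base change. We obtain a map from $\cG$ to the ADHM variety, which lifts to $\mathcal U$ because $\cG$ is normal.

For properness, embed $X$ in $\PP^\infty$ by the level one line bundle. Let $\sigma_0$ be the coordinate that is nonzero exactly on the cell $N_Po$. The universal map over $\Bun^k$ is given by polynomials $p_\sigma$ of degree at most $k$, one for each coordinate $\sigma$, normalized so that $p_{\sigma_0}$ is monic of degree $k$. Their coefficients extend to $\mathcal U$ by normality.

Since $\cO(\mathcal U)$ is noetherian, finitely many of them, say $p_{\sigma_0},\dots,p_{\sigma_l}$, generate the $\cO(\mathcal U)$-module spanned by all. Expressing the others in terms of these gives a linear embedding $\mathcal U\times\PP^l\subset\mathcal U\times\PP^\infty$ through which the universal map factors. Its intersection $\mathcal X$ with $\mathcal U\times X$ is projective over $\mathcal U$. Let $\mathcal Z$ be the closure of $\Bun^k$ in the space of stable maps to the fibres of $\mathcal X\times\PP^1\to\mathcal U$. It is proper over $\mathcal U$.

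As $p_{\sigma_0}$ is monic, the universal map extends to a neighborhood of $\mathcal U\times\infty$. So the maps in $\mathcal Z$ have no component over $\infty$ and take the value $o$ there. This gives a morphism $\mathcal Z\to\cG$ over $\mathcal U$. Its image is dense, and it is closed because $\cG$ is separated. So $\mathcal Z\to\cG$ is surjective, and $\cG$ is proper over $\mathcal U$. \qed

\medskip

\nt{\bf Example.} For $k=1$, Theorem 2 gives
$$Z_1=\sum_{\beta\ \rm long}\frac{u_{\beta^\vee}(a)}{\epsilon_1}\Big(\frac1{\epsilon_1+\epsilon_2+\beta(a)}-\frac1{\epsilon_2}\Big),$$
which simplifies to the known one-instanton formula \cite{KMST}:
$$Z_1=-\frac1{\epsilon_1\epsilon_2}\sum_{\beta\ \rm long}\frac1{(\epsilon_1+\epsilon_2+\beta(a))\,\beta(a)\prod_{\alpha(\beta^\vee)=1}\alpha(a)}.$$

\end{document}
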